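\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{lmodern,amsmath,amssymb,amsthm,microtype,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\V}{\mathcal V}
\newcommand{\Cov}{\operatorname{Cov}}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*,itemsep=2pt,topsep=4pt}

\title[Gaussian independence without a cut]{Gaussian Independence without an Orthogonal Cut:\\ A Counterexample to the U-Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 62E10, 60G15; Secondary 60E10, 60H07}
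\keywords{U-conjecture, unlinked polynomials, independence, Gaussian vector, Wiener chaos}

\begin{document}

\begin{abstract}
Kagan, Linnik and Rao conjectured in 1973 that two independent
polynomials of a standard Gaussian vector use disjoint sets of
coordinates after a rotation. We disprove this with two polynomials in
ten variables with integer coefficients. They are independent at every
variance, and no linear change of coordinates separates their variables.
In finite dimension the conjecture fails for every pair of degrees at
least three, with the possible exception of two cubics. In infinite
dimension it fails for two cubics as well, so that it holds there exactly
when one degree is at most two. Independent polynomials can share all but
twenty-two directions of a space of arbitrarily large dimension.
\end{abstract}
\maketitle

\section{What independence of two polynomials forces}

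An orthogonal projection cuts a standard Gaussian vector $X$ into two
independent parts. For linear forms in $X$ there is no other source of
independence, and the theorems of Craig and Laha say the same of two
polynomials of degree two \cite{Craig,Laha}. Zhao determines which
cumulants survive when a given family of cuts splits a law
\cite[Section~3]{Zhao}. Now fix the law and look for the cut. Does
independence of two polynomial observations always come from one?

Call real polynomials $P,Q$ on $\R^n$ \emph{unlinked} if, after an
orthogonal change of coordinates, $P$ depends only on $x_1,\ldots,x_k$
and $Q$ only on $x_{k+1},\ldots,x_n$. The U-conjecture of Kagan, Linnik
and Rao \cite{KLR} asserts that $P$ and $Q$ are unlinked whenever $P(X)$
and $Q(X)$ are independent; see also \cite{MNPP}. It has been confirmed
for convex and quasi-convex polynomials under symmetry or normalization
hypotheses \cite{BD,BB,Harge,HH}, for two multiple Wiener--It\^o
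integrals \cite{UZ}, and for sums of squares of such integrals
\cite{MNPP}.

The conjecture is false. On $\R^{10}$ put
\begin{equation}\label{eq:FG}
\begin{aligned}
 F&=2x_1+x_2^2+x_3^2,\\
 G&=x_1(x_4^2+x_5^2)+(x_8-1)(x_6^2+x_7^2)\\
  &\qquad+(x_9+x_{10})(x_4x_6+x_5x_7)+(x_9-x_{10})(x_4x_7-x_5x_6).
\end{aligned}
\end{equation}
Then $F(X)^2$ and $G(X)^2$ are independent, although both depend on
$x_1$ and no linear substitution removes this common direction
(Theorem~\ref{thm:main}). The variables $F(X)$ and $G(X)$ themselves are
correlated. All of their dependence sits in the imaginary part of the
joint characteristic function, and squaring discards that part.

Section~\ref{sec:degrees} sorts the conjecture by degree. A polynomial
of degree at most two is unlinked from every polynomial independent of
it. Every other pair of degrees admits a counterexample, which is
finite-dimensional unless both degrees are three
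(Theorem~\ref{thm:degrees}). Section~\ref{sec:shared} shows that the
overlap can fill almost the whole space (Theorem~\ref{thm:shared}).
We do not decide the case of two cubics in finite dimension, the case of
two homogeneous polynomials, or the least dimension of a counterexample.

\section{Independence after two signs are forgotten}\label{sec:signs}

For a polynomial $P$ on a Euclidean space put
\[
 \V(P)=\operatorname{span}\{\nabla P(x)\},\qquad\text{so that}\qquad
 \V(P)^\perp=\{v:\partial_vP\equiv0\}.
\]
Thus $P$ factors through the orthogonal projection on a subspace exactly
when that subspace contains $\V(P)$. It follows that
\begin{equation}\label{eq:unlinked}
 P,Q\ \text{are unlinked}\quad\Longleftrightarrow\quad \V(P)\perp\V(Q).
\end{equation}
For invertible linear $L$ one has $\V(P\circ L)=L^\top\V(P)$. Hence, if
$\V(P)\cap\V(Q)\ne0$, even a nonorthogonal change of coordinates cannot
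separate the variables. Finally $\V(P^2)=\V(P)$, because
$\partial_v(P^2)=2P\,\partial_vP$ and the polynomial ring has no zero
divisors.

\begin{lemma}[The real part decides independence of the moduli]\label{lem:real}
Let $Y,Y'$ be real random variables. Suppose that
\[
 \E\cos(sY+tY')=\alpha(s)\beta(t)\qquad(s,t\in\R)
\]
with $\beta$ even. Then $|Y|$ and $|Y'|$ are independent.
\end{lemma}
\begin{proof}
Averaging the identities at $t$ and $-t$ gives
$\E[\cos(sY)\cos(tY')]=\alpha(s)\beta(t)$. Let $\epsilon,\epsilon'$ be
independent symmetric signs, independent of $(Y,Y')$. The left side is
the joint characteristic function of $\epsilon Y$ and $\epsilon'Y'$.
Since $\alpha(0)\beta(0)=1$, it is the product of its restrictions to
the two axes. So $\epsilon Y$ and $\epsilon'Y'$ are independent, and so
are their moduli.
\end{proof}

\subsection{A uniform mixture of Gaussian covariances}
Below, a \emph{standard exponential} variable has density $e^{-x}$ on
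$(0,\infty)$. Half the sum of the squares of two independent standard
normals has this law. If $A,B$ are independent standard exponentials,
then $A/(A+B)$ is uniform on $[0,1]$ and independent of $A+B$.

An exponential integrated against a uniform variable leaves one term at
each endpoint. On the complex projective line this is the simplest
instance of the formula of Duistermaat and Heckman \cite{DH}. We arrange
that one endpoint term is a product and the other is purely imaginary.

\begin{proposition}[Cancellation of the mixed endpoint]\label{prop:cancel}
Let $A,B,V$ be nonnegative random variables with $T=A+B>0$. Assume that
$U=A/T$ is uniform on $[0,1]$ and independent of $(T,V)$. Given
$(A,B,V)$, let $(Z,W)$ be centered Gaussian with covariance matrix
\[
 \begin{pmatrix}1&A\\ A&V^2\end{pmatrix}.
\]
Let $E$ be a standard exponential independent of $(A,B,V,Z,W)$. For
$\theta>0$ put
\[
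 Y=Z+\theta E,\qquad Y'=W-B/\theta .
\]
Then, with $\operatorname{sinc}u=(\sin u)/u$,
\begin{equation}\label{eq:factor}
 \E\cos(sY+tY')=\frac{e^{-s^2/2}}{1+\theta^2s^2}\;
       \E\!\left[e^{-t^2V^2/2}\operatorname{sinc}(tT/\theta)\right].
\end{equation}
In particular $|Y|$ and $|Y'|$ are independent.
\end{proposition}
\begin{proof}
By continuity we may take $t\ne0$. Integrating in $E$ and in $(Z,W)$
gives
\[
 \E[e^{isY+itY'}\mid A,B,V]
 =\frac{e^{-s^2/2}\,e^{-t^2V^2/2}}{1-i\theta s}\;e^{-stA-itB/\theta}.
\]
Write $A=TU$ and $B=T(1-U)$. At fixed $(T,V)$ the last factor has mean
\[
 \int_0^1e^{-stTu-itT(1-u)/\theta}\,du
 =\frac{e^{-stT}-e^{-itT/\theta}}{tT\,(i/\theta-s)}
 =\frac{\theta\,(e^{-stT}-e^{-itT/\theta})}{itT\,(1+i\theta s)} .
\]
The denominator $1+i\theta s$ is conjugate to the one contributed by $E$.
Therefore
\[
 \E[e^{isY+itY'}\mid T,V]
 =\frac{e^{-s^2/2}\,e^{-t^2V^2/2}}{1+\theta^2s^2}
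  \left[\operatorname{sinc}(tT/\theta)
   +i\,\frac{\cos(tT/\theta)-e^{-stT}}{tT/\theta}\right].
\]
The left side has modulus at most one. Taking real parts and then
expectations proves \eqref{eq:factor}. Its second factor is even in $t$,
so Lemma~\ref{lem:real} applies.
\end{proof}

\subsection{The counterexample in ten variables}

\begin{theorem}[Failure of the U-conjecture]\label{thm:main}
Let $F,G$ be the polynomials \eqref{eq:FG}, and put $P=F^2$, $Q=G^2$.
For every $\sigma>0$ and $X\sim N(0,\sigma^2I_{10})$, the variables
$P(X)$ and $Q(X)$ are independent. The first coordinate vector belongs
to $\V(P)\cap\V(Q)$. In particular $P$ and $Q$ are not unlinked.
\end{theorem}
\begin{proof}
Write $X=\sigma g$ with $g$ standard normal. Put
\[
 Z=g_1,\qquad E=\tfrac12(g_2^2+g_3^2),\qquad
 A=\tfrac12(g_4^2+g_5^2),\qquad B=\tfrac12(g_6^2+g_7^2),
\]
and with $C=g_4g_6+g_5g_7$, $D=g_4g_7-g_5g_6$ put
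\[
 W=Ag_1+Bg_8+\tfrac12(C+D)g_9+\tfrac12(C-D)g_{10}.
\]
Substitution in \eqref{eq:FG} gives
\[
 F(X)=2\sigma\,(Z+\sigma E),\qquad G(X)=2\sigma^3\,(W-B/\sigma).
\]
The variables $A,B,E$ are independent standard exponentials, and $E$ is
independent of $(A,B,Z,W)$. Given $g_4,\ldots,g_7$, the pair $(Z,W)$ is
centered Gaussian, $Z$ has variance one, and the covariance is $A$.
Since $C^2+D^2=4AB$, the conditional variance of $W$ is
\[
 A^2+B^2+\tfrac12(C^2+D^2)=(A+B)^2 .
\]
This conditional law depends only on $(A,B)$.
Proposition~\ref{prop:cancel} applies with $V=A+B$ and $\theta=\sigma$,
and gives the independence.

Let $e_1,\ldots,e_{10}$ be the coordinate vectors. Then
$\nabla F(0)=2e_1$ and $\nabla G(e_4)=e_1$. Thus $e_1$ lies in
$\V(F)=\V(P)$ and in $\V(G)=\V(Q)$. Apply \eqref{eq:unlinked}.
\end{proof}

The cancellation is already visible in second moments. For $\sigma=1$
the two variables are conditionally independent given $X_1$, and
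\[
 \E[P\mid X_1]=4(X_1^2+2X_1)+\text{const},\qquad
 \E[Q\mid X_1]=8(X_1^2-X_1)+\text{const}.
\]
Both conditional means are nonconstant, while
$\Cov(X_1^2+2X_1,X_1^2-X_1)=2-2=0$. By contrast $\Cov(F,G)=4$.

There is also a matrix reading. With $y=(x_4+ix_5,\,x_6+ix_7)^\top$ one
has $G=y^*My-|y_2|^2$, where $M$ is a $2\times2$ matrix from the Gaussian
unitary ensemble with diagonal $(x_1,x_8)$. The polynomial $F$ is twice
the sum of $M_{11}$ and an independent standard exponential.

\"Ust\"unel and Zakai proved that two multiple Wiener--It\^o integrals
are independent exactly when their Malliavin derivatives are almost
surely orthogonal \cite{UZ}. In our example
$\langle\nabla P,\nabla Q\rangle=8FG\,(x_4^2+x_5^2)$. Their criterion
therefore does not extend to finite sums of such integrals.

\begin{corollary}[Normal samples and arbitrary patterns of linking]\label{cor:samples}
\leavevmode
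\begin{enumerate}
\item For a normal sample of size $n\ge11$ there are two polynomial
statistics which are independent for every value of the mean and the
variance, and which are not unlinked.
\item For every finite simple graph there are mutually independent
polynomials of a standard Gaussian vector, indexed by the vertices, such
that two of them are unlinked exactly when their vertices are not
adjacent.
\end{enumerate}
\end{corollary}
\begin{proof}
For (i), evaluate $P$ and $Q$ on ten orthonormal contrasts of the sample.
These have law $N(0,\sigma^2I_{10})$, and the first contrast is a common
direction.

For (ii), take a separate copy of $\R^{10}$ for each edge. Give its copy
of $P$ to one endpoint and its copy of $Q$ to the other. At each vertex
add the polynomials received. All the summands are mutually independent,
hence so are the sums. Nonadjacent vertices use disjoint variables. For
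adjacent vertices the inner product of the gradients is a copy of the
nonzero polynomial $\langle\nabla P,\nabla Q\rangle$.
\end{proof}

\section{Which degrees force a cut?}\label{sec:degrees}

Let $X$ be an isonormal Gaussian process on a real separable Hilbert
space $H$. A \emph{polynomial of degree $p$} is an element of the sum of
the Wiener chaoses of orders $0,\ldots,p$ with nonzero component of
order $p$. Two polynomials are \emph{unlinked} if they are measurable
with respect to $X(K)$ and $X(K^\perp)$, respectively, for some closed
subspace $K$. For $H=\R^n$ these are the previous notions. We use the
Hermite expansion and the Malliavin derivative $D$ as in
\cite[Sections~1.1--1.2]{Nualart}. The derivative of an
$X(K)$-measurable polynomial takes its values in $K$. Unlinked
polynomials therefore satisfy $\langle DP,DQ\rangle=0$ almost surely.

\subsection{One polynomial of degree at most two}
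The next statement extends the theorems of Craig and Laha
\cite{Craig,Laha} to a second polynomial of any degree. It marks the
boundary of the counterexamples. Its proof uses the classical device of
exponential tilting, and we claim no novelty for the statement in finite
dimension.

\begin{proposition}[A quadratic polynomial forces a cut]\label{prop:quadratic}
Let $P,Q$ be independent polynomials over $H$. If $\deg P\le2$, then
they are unlinked.
\end{proposition}
\begin{proof}
We may assume $Q\ne0$. Diagonalize the second-order kernel of $P$. In a
suitable orthonormal basis of $H$, with Gaussian coordinates $g_j$,
\[
 P=c+b_0g_0+\sum_{j\in J}\big(\lambda_j(g_j^2-1)+b_jg_j\big).
\]
Here $0\notin J$, every $\lambda_j$ is nonzero, and both coefficient
sequences are square summable. The term $b_0g_0$ may be absent. It
suffices to show that the Hermite expansion of $Q$ involves no $g_j$
with $j\in J$, and does not involve $g_0$ if $b_0\ne0$.

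Suppose $J\ne\varnothing$. Let $\lambda$ be a coefficient $\lambda_j$ of
largest modulus. Changing the sign of $P$, assume $\lambda>0$. The set
$J_1=\{j:\lambda_j=\lambda\}$ is finite. Write $P=P_1+P_2$, with $P_1$
the sum of the terms indexed by $J_1$. Put $u_0=1/(2\lambda)$. The
Gaussian integral in each coordinate shows that $\E e^{uP}$ is finite for
$0\le u<u_0$. Since the remaining $\lambda_j$ stay below $\lambda$ by a
fixed amount, $\E e^{uP_2}$ is finite and continuous on $[0,u_0]$.

Tilt the probability by $e^{uP}$, $0<u<u_0$. By independence the second
moment of $Q$ is unchanged. The coordinates in $J_1$ become independent
normals of variance $v=(1-2u\lambda)^{-1}$. They remain independent of
the other coordinates, whose law is tilted by $e^{uP_2}$. Expand
$Q=\sum_m g^mQ_m$ in monomials of the coordinates in $J_1$, with
coefficients depending on the other coordinates. Choose $m$ of maximal
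total degree with $Q_m\ne0$. In the orthonormal Hermite basis for the
tilted law of the $J_1$-coordinates, the coefficient of index $m$ is
$\sqrt{m!}\,v^{|m|/2}Q_m$. Bessel's inequality gives
\[
 \E Q^2\ \ge\ v^{|m|}\,\frac{\E[Q_m^2e^{uP_2}]}{\E e^{uP_2}} .
\]
As $u\uparrow u_0$ we have $v\to\infty$, and the quotient has a positive
lower limit by Fatou's lemma. Hence $m=0$, and $Q$ involves no
coordinate in $J_1$.

Now $P_1$ is independent of $(P_2,Q)$, and its characteristic function
has no real zero. Cancelling it from the joint characteristic function
of $(P,Q)$ shows that $P_2$ and $Q$ are independent. Repeat the argument
with $P_2$. Only finitely many $|\lambda_j|$ exceed any positive number,
so each $j\in J$ is reached after finitely many steps. Thus $Q$ involves
no coordinate in $J$.

Consequently $P-b_0g_0$ is independent of $(g_0,Q)$. Its characteristic
function is a convergent product of nonzero factors and has no real
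zero. The same cancellation makes $b_0g_0$ independent of $Q$. If
$b_0\ne0$, the polynomial $\E[Q^2\mid g_0]$ is therefore constant. Its
degree is twice the degree of $Q$ in $g_0$, so $Q$ does not involve
$g_0$.
\end{proof}

\subsection{All higher degrees}
Multiplication by an independent symmetric variable forgets a sign just
as squaring does, at a smaller cost in degree. Applied to \eqref{eq:FG}
it gives a cubic and a quartic. Two cubics require a pair of quadratic
polynomials with independent moduli. In infinite dimension such a pair
comes from the hyperbolic secant law, which L\'evy found for the
stochastic area \cite{Levy}.

\begin{theorem}[Classification by degree]\label{thm:degrees}
Let $1\le p\le q$ be integers.
\begin{enumerate}
\item If $p\ge3$ and $q\ge4$, there are independent polynomials of
degrees $p$ and $q$ on $\R^{p+q+5}$ which are not unlinked.
\item If $H$ is infinite dimensional, all independent pairs of
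polynomials of degrees $p$ and $q$ over $H$ are unlinked if and only if
$p\le2$.
\end{enumerate}
\end{theorem}
\begin{proof}
Suppose $|Y|$ and $|Y'|$ are independent. Let $\xi,\eta$ be independent
symmetric variables, independent of $(Y,Y')$. Conditioning on $(Y,Y')$
shows that $(\xi Y,\eta Y')$ has the law of $(\xi|Y|,\eta|Y'|)$. Thus
$\xi Y$ and $\eta Y'$ are independent.

For (i), take $Y=F$ and $Y'=G$. Let $\xi$ and $\eta$ be products of
$p-2$ and $q-3$ new coordinates. The polynomials $\xi F$ and $\eta G$
have the required degrees and use $p+q+5$ variables. Only $x_1$ occurs
in both. The inner product of their gradients is
$2\xi\eta(x_4^2+x_5^2)$, which is not identically zero.

For (ii), sufficiency is Proposition~\ref{prop:quadratic}. For the
converse take independent standard exponentials $E_k$, $k\in\mathbb Z$,
each formed from two coordinates. For $0<\vartheta<\pi$ put
\[
 N_\vartheta=\cot\vartheta+\sum_{k\in\mathbb Z}\frac{E_k-1}{\vartheta+k\pi}.
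\]
The series converges in $L^2$ and defines a polynomial of degree two.
Hadamard's product for the sine reads
\[
 \frac{\sin(\vartheta-u)}{\sin\vartheta}
 =e^{-u\cot\vartheta}\prod_{k\in\mathbb Z}
   \Big(1-\frac{u}{\vartheta+k\pi}\Big)e^{u/(\vartheta+k\pi)} .
\]
At $u=is$ it gives
\[
 \E e^{isN_\vartheta}=\frac{\sin\vartheta}{\sin(\vartheta-is)}
 =\frac1{\cosh s-i\cot\vartheta\,\sinh s}.
\]
On three disjoint sets of coordinates let $S$ be a copy of $N_{\pi/2}$
and let $N,N'$ be copies of $N_{\pi/4}$. Put $Y=S+N$ and $Y'=S-N'$. Since
$\cosh^2s+\sinh^2s=\cosh2s$,
\[
 \E e^{isY+itY'}
 =\frac{(\cosh s+i\sinh s)(\cosh t-i\sinh t)}
       {\cosh(s+t)\,\cosh2s\,\cosh2t}.
\]
The numerator has real part $\cosh(s+t)$. Hence
$\E\cos(sY+tY')=1/(\cosh2s\cosh2t)$, and $|Y|,|Y'|$ are independent by
Lemma~\ref{lem:real}. For $p,q\ge3$ let $\xi,\eta$ be products of $p-2$
and $q-2$ further coordinates. Then $\xi Y$ and $\eta Y'$ are
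independent of degrees $p$ and $q$. They are not unlinked, since
\[
 \langle D(\xi Y),D(\eta Y')\rangle=\xi\eta\,\|DS\|^2\ne0
 \quad\text{almost surely}.\qedhere
\]
\end{proof}

\section{How many directions can be shared?}\label{sec:shared}

The pair of Theorem~\ref{thm:main} shares one direction out of ten. One
might still expect independent polynomials to need a fixed proportion of
unshared directions. That also fails. We let the common variables be the
coefficients of a random trigonometric polynomial. Each of the two
observations reads it through its own random angle, and the conditional
covariance keeps the law required in Proposition~\ref{prop:cancel}.

\begin{theorem}[Overlap of bounded codimension]\label{thm:shared}
For every $k\ge1$ there are polynomials $P,Q$ on $\R^{2k+22}$ which are
independent under the standard Gaussian law and satisfy
\[
 \dim\big(\V(P)\cap\V(Q)\big)\ge2k .
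\]
\end{theorem}
\begin{proof}
\emph{The variables.}
Let $\mathcal T$ be the space of real trigonometric polynomials of degree
at most $k$, with inner product $(2\pi)^{-1}\int_0^{2\pi}fh\,d\tau$. Its
dimension is $d=2k+1$. Evaluation at $\psi$ is represented by a vector
$\delta_\psi\in\mathcal T$ with $\|\delta_\psi\|^2=d$. Put
$a(\tau)=(k+1)^{-1}\sum_{j=0}^ke^{ij\tau}$. Since $|a|\le1$, the
Fej\'er--Riesz theorem gives $b(\tau)=\sum_{j=0}^kb_je^{ij\tau}$ with
$|a|^2+|b|^2=1$. Thus $u(\tau)=(a(\tau),b(\tau),0)^\top$ is a unit vector
in $\C^3$.

Let $\mathcal H$ be the nine-dimensional real space of Hermitian
$3\times3$ matrices with the Hilbert--Schmidt inner product. For an angle
$\varphi$ define $L_\varphi:\mathcal H\to\mathcal T$ by
\[
 (L_\varphi R)(\tau)=u(\tau-\varphi)^*R\,u(\tau-\varphi).
\]
This is a contraction, and $\|L_\varphi R\|$ does not depend on
$\varphi$. With $K=(I-L_0^*L_0)^{1/2}$ we have
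\begin{equation}\label{eq:isometry}
 \|L_\varphi R\|^2+\|KR\|^2=\|R\|^2 .
\end{equation}
Take a standard Gaussian vector
\[
 (z,M,y,w,\xi,\eta)\in
 \mathcal T\times\mathcal H\times\C^3\times\C\times\C\times\C,
\]
where real and imaginary parts of the complex coordinates have variance
one. The real dimension is $d+9+6+6=2k+22$. Define angles by
$e^{i\psi}=\xi/\bar\xi$ and $e^{i\varphi}=\eta/\bar\eta$. With $R=yy^*/2$
put
\[
 Z=\frac{z(\psi)}{\sqrt d},\qquad
 W=\sqrt d\,\big(\langle z,L_\varphi R\rangle+\langle M,KR\rangle\big),
 \qquad E=\frac{|w|^2}2,\qquad B=\frac{|y_3|^2}2,
\]
and $Y=Z+E$, $Y'=W-B$.

\emph{Independence.}
Given $(\xi,\eta,y)$, the pair $(Z,W)$ is centered Gaussian and $Z$ has
variance one. By \eqref{eq:isometry} the variance of $W$ is $V^2$, where
$V=\sqrt d\,|y|^2/2$. The covariance is
\[
 A=\langle\delta_\psi,L_\varphi R\rangle=\tfrac12|u(\psi-\varphi)^*y|^2 .
\]
Now condition only on $(\xi,\eta)$. The vectors $u(\psi-\varphi)$ and
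$(0,0,1)^\top$ are orthonormal. Completing them to a unitary basis shows
that $A$, $B$ and $|y|^2/2-A-B$ are independent standard exponentials.
Hence $A/(A+B)$ is uniform and independent of $(A+B,V)$.
Proposition~\ref{prop:cancel} applies with $\theta=1$ under this
conditional law. Moreover the conditional law of $(A,B,V)$, and with it
that of $(Y,Y')$, does not depend on $(\xi,\eta)$. Therefore
$\xi,\eta,|Y|,|Y'|$ are mutually independent.

For $|j|\le k$ one has $|\xi|^{2k}e^{ij\psi}=\xi^{k+j}\bar\xi^{\,k-j}$,
and likewise for $\eta$ and $\varphi$. So
\[
 \widetilde F=|\xi|^{2k}Y,\qquad \widetilde G=|\eta|^{2k}Y'
\]
are real polynomials. Their squares $P=\widetilde F^2$ and
$Q=\widetilde G^2$ are independent.

\emph{The shared directions.}
At a point with $z=0$, $w=0$ and $|\xi|=1$, the gradient of
$\widetilde F$ is the vector $\delta_\psi/\sqrt d$ of $\mathcal T$. These
vectors span $\mathcal T$, so $\mathcal T\subset\V(P)$.

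At a point with $z=0$, $M=0$, $y=(\sqrt2,0,0)^\top$ and $|\eta|=1$, the
gradient of $\widetilde G$ is
\[
 \sqrt d\,\big(|a(\,\cdot-\varphi)|^2,\ KR\big)\in\mathcal T\times\mathcal H,
 \qquad R=\operatorname{diag}(1,0,0).
\]
Its second component does not depend on $\varphi$. Subtracting the
average over $\varphi$ shows that $\V(Q)$ contains every translate of
$|a|^2-(k+1)^{-1}$. This function has the nonzero Fourier coefficient
$(k+1-|j|)/(k+1)^2$ at each frequency $1\le|j|\le k$. Its translates
therefore span the mean-zero subspace of $\mathcal T$, which has
dimension $2k$ and lies in $\V(P)\cap\V(Q)$.
\end{proof}

\section*{Use of generative AI}
This paper, including its proofs, was produced by an AI system.

\end{document}
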